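\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcG}{\mathcal G}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
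\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fO}{\mathfrak O}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\title{Arithmetic Mirror Symmetry for Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a split simple group over a global function field and its Langlands dual have the same number of cusp forms with prescribed generic ramification. The conductors are arbitrary; the characteristic is assumed large and the constant field must contain certain roots of unity. This is an arithmetic form of the mirror symmetry of T. Hausel and M. Thaddeus, whose motivic form for complex character stacks was proved by L. de Amorin. We write the number of cusp forms as a sum over pairs made of an automorphism of a Higgs field and an endoscopic character, and we show that Langlands duality interchanges the two. As a consequence, a curve over a finite field carries as many $\SL_n$-local systems as $\PGL_n$-local systems with given generic, possibly wild, local monodromy.
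\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part*{Introduction}

Let $G$ be a split semisimple group over a finite field $k=\F_q$ of characteristic $p$, and let $G^\vee$ be the split group over the same field with the dual root datum. Let $X$ be a smooth, projective and geometrically connected curve over $k$, with function field $F$ and adeles $\A$, and let $S$ be a non-empty finite set of places. Fix a Borel subgroup $TU$ of $G$ and, for each $x\in S$, a smooth character $\theta_x$ of $T(\mcO_x)$, of any conductor. The number of cusp forms with ramification $\theta=(\theta_x)$ is
\begin{equation}\label{eq:intro}
d(G,\theta)=\sum_\pi m(\pi)\prod_{x\in S}\dim \big((\pi_x)_U\big)^{\theta_x}.
\end{equation}
Here $\pi$ runs over the cuspidal representations of $G(\A)$ that are unramified outside $S$, $m(\pi)$ is the multiplicity, and the last factor is the $\theta_x$-eigenspace of the Jacquet module.

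Over $\C$, the moduli spaces of $G$- and $G^\vee$-local systems on a curve are expected to be mirror to each other \cite{HT}. De Amorin \cite{dA} showed that, for generic semisimple monodromies, one of them regular, they have the same stringy motive. Our aim is to show that this symmetry also holds over $k$, where local systems are replaced by automorphic forms. Let $\Phi$, $W$ and $h$ be the root system, the Weyl group and the largest Coxeter number of a simple factor of $G$. Put
\[ n_G=n \text{ for } \SL_n/\mu_d,\qquad n_G=2 \text{ for } \Sp_{2n} \text{ and } \SO_{2n+1},\qquad n_G=|W| \text{ otherwise.}\]
The following assumptions are in force in the whole paper:
\begin{itemize}
\item[-] $G$ is simply connected, adjoint, or $\SL_n/\mu_d$ (any other simple group is its own dual),
\item[-] $p>2h|\Phi|$ and $q\equiv 1 \pmod{n_G}$.
\end{itemize}
We call $\theta$ \emph{untwisted} if each $\theta_x$ is trivial on the $n_G$-torsion of $T(\mcO_x)$. We call it \emph{generic} if it satisfies the usual condition that rules out reducible local systems, see Definition \ref{def:generic}. Fix a $W$-equivariant isogeny $\nu:T^\vee\to T$ of degree prime to $p$. A tuple $\theta^\vee$ for $G^\vee$ is \emph{dual} to $\theta$ if each $\theta^\vee_x$ agrees with $\theta_x\circ\nu$ on the pro-$p$ part of $T^\vee(\mcO_x)$. The tame parts need not be related.

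\begin{thmx}[Theorem \ref{thm:main} and Corollary \ref{cor:cusp}]\label{thmA}
Let $\theta$ and $\theta^\vee$ be generic, untwisted, and dual to each other. Then
\[ d(G,\theta)=d(G^\vee,\theta^\vee).\]
\end{thmx}

For instance, $\Sp_{2n}$ and $\SO_{2n+1}$ have equally many such cusp forms over any function field of large characteristic. This is not a case of functoriality: the two groups have different Hecke algebras, and we do not produce a map between their cusp forms. In the text we also allow non-split unramified tori at the places of $S$. This covers Deligne--Lusztig supercuspidal representations of depth zero and toral ones of odd depth.

In type A the Langlands correspondence turns Theorem \ref{thmA} into a statement on arithmetic character stacks. For $x\in S$, let $\theta_{x,1},\dots,\theta_{x,n}$ be distinct characters of $\mcO_x^\times$, of order prime to $n$ and with trivial product. By class field theory they define a homomorphism $\iota_x$ from the inertia group at $x$ to $\SL_n(\Ql)$. Let $\Loc(\SL_n)$ and $\Loc(\PGL_n)$ be the sets of conjugacy classes of continuous homomorphisms from $\pi_1(X\setminus S)$ to $\SL_n(\Ql)$ and $\PGL_n(\Ql)$ whose local monodromies are conjugate to the $\iota_x$.

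\begin{thmx}[Theorem \ref{thm:local-systems}]
If $(\theta_{x,i})$ is generic, then $|\Loc(\SL_n)|=|\Loc(\PGL_n)|$.
\end{thmx}

Two circles of ideas point towards these results. First, $X$ behaves like a three-manifold fibered over the circle, and spaces of automorphic forms are the analogues of skein modules. Ben-Zvi, Gunningham, Jordan and Safronov conjectured that the skein modules of a closed three-manifold for $G$ and $G^\vee$ have the same dimension \cite{Jordan}. Theorem \ref{thmA} is an arithmetic counterpart.

Second, counts of cusp forms are known to be related to counts of Higgs bundles, see \cite{Deligne}. The closest earlier result is due to H. Yu \cite{HYu}. For regular Deligne--Lusztig types of depth zero, split at one rational place, he expresses the number of cusp forms through Hitchin stacks of centralizers in $G$. His tools are a truncated trace formula and Springer's hypothesis, and we use the latter in the same way. Jakob and Yun \cite{JY} have a related formula for indecomposable $G$-bundles. On the other hand, Hausel \cite{Hausel} and Frenkel--Witten \cite{FW} linked mirror symmetry to endoscopy. Groechenig, Wyss and Ziegler proved the Hausel--Thaddeus conjecture \cite{GWZ1}, and then showed that dual anisotropic Hitchin fibers, for a divisor of even degree and with a split rational point, have matching stringy point counts \cite{GWZ2}. From this they deduce Ng\^o's fundamental lemmas \cite{Ngo}. We go the other way and take Ng\^o's theorems as input, in a setting with poles of any order and non-split tori. To our knowledge, the equality of Theorem \ref{thmA} has not been stated before.

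The main step is an exact formula. We state it here for split tori; the sum runs over the finite set $\mcB$ of rational points of a Hitchin base determined by $\theta$, and $T_a$ is the torus over $F$ attached to $a$.

\begin{thmx}[Theorem \ref{thm:formula}]
Let $\theta$ be generic and untwisted, and let $q$ be large with respect to $G$ and $\deg S$. Then
\[ d(G,\theta)=\sum_{a\in\mcB}c(a)\sum_{(t,\kappa)}\ \prod_{v\notin S}J_v(a,\Phi_{t,\kappa}),\qquad \Phi_{t,\kappa}=\{\alpha:\alpha(t)=1,\ \kappa(\alpha^\vee)=1\}.\]
Here $t$ is a torsion point of $T_a(F)$, $\kappa$ is a Galois invariant point of the complex dual torus, $c(a)$ is a volume, and $J_v(a,\Phi_{t,\kappa})$ is a stable orbital integral for the group with roots $\Phi_{t,\kappa}$.
\end{thmx}

Passing from $G$ to $G^\vee$ interchanges $t$ and $\kappa$. This is the arithmetic version of the duality between automorphisms and connected components of cells found in \cite{dA}. Three points are needed to make it exact. The wild part of $\theta$ becomes linear on nilpotent elements, however large the conductor is compared with $p$ (Lemma \ref{lem:linear}). Genericity produces a cancellation on each bundle, so no truncation is needed (Lemma \ref{lem:cancel}). Finally, for non-split tori, the Deligne--Lusztig sign attached to $t$ is the mirror of the sign that $\kappa$ takes on the Kostant section (Lemma \ref{lem:sign}).

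The first part contains the local results, the second one the formula, and the third one the duality. We do not treat non-generic ramification, ramified tori, or types that involve a Weil representation.

\part{Local types}

\section{Preliminaries}

\subsection{Conventions and notations}

The genus of $X$ is $g$. For a place $v$ we write $F_v\supset\mcO_v=k_v[[\varpi_v]]$ and $q_v=|k_v|$. A bar denotes reduction modulo $\varpi_v$, and a dot denotes the adjoint action. For $t$ in a maximal torus and $Y$ in its Lie algebra, $\Phi_t$ and $\Phi_Y$ are the sets of roots with $\alpha(t)=1$ and $\alpha(Y)=0$. The group generated by the reflections in $\Psi\subset\Phi$ is $W(\Psi)$.

The canonical class of $X$ is a square \cite[Ch.~XIII, \S12]{Weil}. We fix a rational $1$-form $\omega$ with divisor $\sum_v 2d_v\,v$, where $d_x=0$ for $x\in S$. We also fix a non-degenerate invariant form $\langle\ ,\ \rangle$ on $\g$ and a non-trivial character $\psi_0$ of $k$, and put
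\[\psi_v(Y,Z)=\psi_0\big(\Tr_{k_v/k}\Res_v\langle Y,Z\rangle\omega\big),\qquad Y,Z\in\g(F_v).\]
Orthogonal lattices are taken for $\psi_v$. For $\psi=\prod_v\psi_v$, the subgroup $\g(F)\subset\g(\A)$ is its own orthogonal.

We will use the following standard facts. Centralizers of semisimple elements of $\g$ are Levi subgroups, and stabilizers in $W$ of families of vectors of $\ft(\bar k)$ are generated by reflections \cite{Steinberg}. There is an equivariant isomorphism $\exp$ from the nilpotent cone to the unipotent variety, additive on lines, with
\[\Ad(\exp N)=\sum_{j\le 2h-2}(\ad N)^j/j!.\]
Since $G$ is split, $\ker^1(F,G)$ is trivial; in particular all $G$-bundles on $X$ are generically trivial, see \cite[\S8]{VL}.

\subsection{A result of Springer and Kazhdan}

Let $M\subset G_{k_x}$ be a connected reductive subgroup of maximal rank, and $T'$ a maximal torus of $M$ with roots $\Phi'$. A Frobenius orbit of roots is \emph{symmetric} if it is stable under $-1$. For a set of roots $\Psi=-\Psi$ stable under Frobenius, put
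\[\varepsilon(\Psi)=(-1)^{\#\{\text{symmetric orbits in }\Psi\}},\qquad e(\Psi)=\varepsilon(\Psi)\,q_x^{-|\Psi|/2}.\]
Fix a positive system and count the positive roots that Frobenius makes negative. A symmetric orbit contains an odd number of them, and two opposite orbits contain equally many. Hence $\varepsilon(\Phi')$ is the sign $\varepsilon_M\varepsilon_{T'}$ of \cite{DL}.

\begin{thm}[\cite{Springer,Kazhdan}, see also \cite{Letellier}]\label{thm:springer}
Let $r\in \operatorname{Lie}T'(k_x)$ be regular in $M$, and put $\psi_r(Z)=\psi_0(\Tr\langle r,Z\rangle)$. Let $Y$ and $N$ be commuting semisimple and nilpotent elements of $\operatorname{Lie}M(k_x)$. With $m$ running over $M(k_x)/T'(k_x)$, the Green function satisfies
\[Q^M_{T'}(\exp N)=e(\Phi')\sum_m\psi_r(m^{-1}\cdot N),\]
and
\[e(\Phi')\sum_m\psi_r\big(m^{-1}\cdot(Y+N)\big)=\sum_{m:\ m^{-1}\cdot Y\in\operatorname{Lie}T'}e(\Phi'_{m^{-1}\cdot Y})\,\psi_r\big(m^{-1}\cdot(Y+N)\big).\]
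\end{thm}

\subsection{Torsion points}

The isogeny type of $G$ matters only in the next lemma.

\begin{lema}\label{lem:torsion}
Let $W'\subset W$ be a subgroup that fixes no non-zero cocharacter.
\begin{enumerate}
\item The groups $T(\bar k)^{W'}$ and $T(\C)^{W'}$ are killed by $n_G$. In particular $T(\bar k)^{W'}\subset T(k)$.
\item Let $t\in T(k)^{W'}$ and $H=Z_G(t)^\circ$. Then $Z_G(t)=H\rtimes\Omega$ for a subgroup $\Omega\subset N_G(T)(k)$ that preserves a pinning of $H$ defined over $k$.
\end{enumerate}
\end{lema}
\begin{proof}
The sum of the elements of $W'$ is zero on cocharacters, so $t^{|W'|}=1$. For $\Sp_{2n}$ and $\SO_{2n+1}$, each coordinate of $T$ is inverted by some element of $W'$, so $t^2=1$.

Let $G=\SL_n/\mu_d$ and lift $t$ to $\tilde t\in\SL_n$. The homomorphism $w\mapsto w(\tilde t)\tilde t^{-1}$ maps $W'$ onto some $\mu_e\subset\mu_d$. As $W'$ is transitive, the eigenvalues of $\tilde t$ form one coset of $\mu_e$, each with multiplicity $m=n/e$. Taking determinants, $\tilde t^{\,n}=(-1)^{m(e-1)}\in\mu_e$, which proves (1). The group $Z_G(t)/H$ is generated by the matrix that permutes the $e$ blocks cyclically. If its determinant is $-1$, then $m$ is odd and $e$ is even, and we multiply one block by $-1$. In both cases we get a pinned element of order $e$ in $G(k)$.

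If $G$ is simply connected, $Z_G(t)$ is connected. Suppose finally that $G$ is adjoint; we may take it simple. Let $\tilde\Delta$ consist of the simple roots and the lowest root $\alpha_0$. After conjugating $t$, the system $\Phi_t$ has a basis inside $\tilde\Delta$, and the stabilizer of $t$ in $W$ is $W(\Phi_t)\rtimes\Omega_0$ with $\Omega_0$ preserving $\tilde\Delta$ and that basis \cite[\S3]{Bonnafe}. Take a Chevalley basis $(e_\alpha)$. Each $w\in\Omega_0$ has a unique lift $\dot w$ with $\dot w\cdot e_\alpha=e_{w\alpha}$ for all simple $\alpha$, and it is defined over $\Z$. The same equation holds for $\alpha_0$. Indeed, over $\C$ some invariant polynomial restricts on $\bigoplus_{\alpha\in\tilde\Delta}\g_\alpha$ to $\prod z_\alpha^{m_\alpha}$, where $\sum m_\alpha\alpha=0$ and $m_{w\alpha_0}=m_{\alpha_0}=1$ \cite{Kostant}. Thus the $\dot w$ form the required subgroup.
\end{proof}

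\section{Types}\label{sec:types}

\subsection{Definition}

Fix $x\in S$ and write $\mcO=\mcO_x$ and $\varpi=\varpi_x$. A \emph{local datum} is a maximal torus $T_x\subset G_{k_x}$ together with a smooth character $\theta_x$ of $T_x(\mcO)$. Let $k'$ be the splitting field of $T_x$ and $\mcO'=k'[[\varpi]]$. The degree $[k':k_x]$ is prime to $p$, so taking Galois invariants is exact on pro-$p$ groups. Roots are taken with respect to $T_x$.

Let $c_\alpha$ be the least $c\geq1$ such that $\theta_x\circ\Nm\circ\,\alpha^\vee$ is trivial on $1+\varpi^c\mcO'$, and let $\Phi^c=\{\alpha:c_\alpha\le c\}$. A coroot in the rational span of a set of coroots lies in its $\Z_{(p)}$-span. Hence each $\Phi^c$ is a Levi subsystem. We call $L\subset G_{k_x}$ the subgroup with roots $\Phi^1$.

\begin{Def}
The datum is \emph{polarized} if we are given a Frobenius invariant $y\in X_*(T_x)\otimes\R$ such that $\alpha(y)=0$ when $c_\alpha=1$, and $\alpha(y)\ne0$ when $c_\alpha>1$ is odd. We rescale $y$ so that $|\alpha(y)|<1/4$ for all roots.
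\end{Def}

\begin{ex}
If $T_x$ is split, any $\theta_x$ can be polarized by a general $y$ central in $L$. For an arbitrary $T_x$ we can take $y=0$ if $\theta_x$ is tame or, more generally, if each $c_\alpha$ is even or $1$.
\end{ex}

All data will be polarized. The groups below are special cases of those in \cite{Roche,JKYu}; we describe them in a way suited to nilpotent elements. For $\beta\in\Q\Phi$ let $c_\beta$ be the least $c\geq 1$ with $\beta\in\Q\Phi^c$, and put
\[f(\beta)=\left\lceil \tfrac12(c_\beta-1)-\beta(y)\right\rceil.\]
This function is subadditive. It vanishes on $\Q\Phi^1$ and is positive on the other weights of $\operatorname{End}\g$. For roots $\alpha\notin\Phi^1$,
\begin{equation}\label{eq:f}
f(\alpha)+f(-\alpha)=c_\alpha\qquad\text{and}\qquad f(\alpha)+\alpha(y)>\tfrac12(c_\alpha-1).
\end{equation}
The endomorphisms of $\g(\mcO')$ whose component of weight $\beta$ is divisible by $\varpi^{f(\beta)}$, for all $\beta$, form an algebra $\fO$. Put
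\[K_x=\{\gamma\in G(\mcO):\Ad\gamma\in\fO\},\qquad \fk_x=\{Z\in\g(\mcO):\ad Z\in\fO\}.\]
Thus $\fk_x\otimes\mcO'=\ft_x(\mcO')\oplus\bigoplus_\alpha\varpi^{f(\alpha)}\g_\alpha(\mcO')$. The reduction of an element of $K_x$ commutes with $Z(L)^\circ$, so $K_x$ maps onto $L(k_x)$. Let $K_x^+$ be the kernel and $K_x^\flat=T_x(k_x)K^+_x$.

The analogous group $K_x'\subset G(\mcO')$ contains $T_x(\mcO')$ and the root subgroups $U_\alpha(\varpi^{f(\alpha)}\mcO')$. Comparing leading terms, we see that these generate it topologically, and that $K_x$ and $\fk_x$ have the same graded pieces in positive degrees for the $\varpi$-adic filtration. The case $\theta_x=1$ gives $G(\mcO)$ and $\g(\mcO)$, so the next lemma applies at all places.

\begin{lema}\label{lem:jordan}
\leavevmode
\begin{enumerate}
\item A nilpotent $N\in\g(F_x)$ lies in $\fk_x$ if and only if $\exp N\in K_x$.
\item The lattice $\fk_x$ is stable under $p$-th powers. If $Y\in\fk_x$ satisfies $Y^{[p^m]}=Y$ for some $m\geq1$, then $Y$ is $K_x^+$-conjugate to the constant element $\bar Y$.
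\end{enumerate}
\end{lema}
\begin{proof}
Each of $\ad N$ and $\Ad(\exp N)$ is a polynomial in the other, and $\ad(Z^{[p]})=(\ad Z)^p$. This gives (1) and the stability. Suppose that $Y\equiv\bar Y+\varpi^nY_n$ modulo $\varpi^{n+1}$. As $\ad\bar Y$ is semisimple on the $n$-th graded piece of $\fk_x$, we can conjugate by an element of $K_x$ congruent to $1$ modulo $\varpi^n$ to get $[\bar Y,Y_n]=0$. Then $Y^{[p^m]}\equiv \bar Y$ modulo $\varpi^{n+1}$, so $Y_n=0$. We conclude by induction on $n$.
\end{proof}

\subsection{The character}

Let $A'$ be the quotient of the pro-$p$ part of $T_x(\mcO')$ by the subgroups $\alpha^\vee(1+\varpi^{c_\alpha}\mcO')$. On the pro-$p$ part of $T_x(\mcO)$, the character $\theta_x$ factors through the group $A$ of Galois invariants of $A'$.

Choose simple roots $\alpha_i$ such that each $\Phi^c$ is spanned by those it contains, and put $c_i=c_{\alpha_i}$. Let $\mathfrak u_i$ be the nilradical of the maximal parabolic subalgebra attached to $\alpha_i$. Let $v_i$ span $\det\mathfrak u_i\subset\bigwedge^{\dim\mathfrak u_i}\g$, and let $\lambda_i$ be its weight. It is a multiple prime to $p$ of the $i$-th fundamental weight. So the $\lambda_i$ identify $A'$ with $\prod_i(1+\varpi\mcO')/(1+\varpi^{c_i}\mcO')$. Write $\Delta_i(\gamma)$ for the coefficient of $v_i$ in $\gamma v_i$, and $Z_\ft$ for the component of $Z$ in $\ft_x$.

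\begin{lema}\label{lem:tau}
Let $c_i\geq2$. Modulo $\varpi^{c_i}$, the function $\Delta_i$ is multiplicative on $K_x'$, and $Z\mapsto d\lambda_i(Z_\ft)$ is $K_x$-invariant on $\fk_x$.
\end{lema}
\begin{proof}
For a constant vector $w$ of weight $\mu$, give $\varpi^nw$ the valuation $n+(\mu-\lambda_i)(y)$. Write operators in blocks with respect to the line of $v_i$ and the sum of the other weight spaces. We claim that, for elements of $K_x'$ and of $\fk_x$, the diagonal blocks do not lower valuations and the other two raise them by more than $\frac12(c_i-1)$. It suffices to check this on generators. The torus and the root subgroups with $c_\alpha<c_i$ are block diagonal, and for the other roots we use \eqref{eq:f}. Therefore, in a product, the off-diagonal blocks change the coefficient of $v_i$ by an element of valuation greater than $c_i-1$.
\end{proof}

Dividing each $\Delta_i$ by its constant term, we obtain a homomorphism $\tau:K'_x\to A'$. It kills $T_x(k')$ and the root subgroups, and it is the projection on the pro-$p$ part of $T_x(\mcO')$. These properties determine it, so it is Galois equivariant and maps $K_x$ to $A$. We define a virtual character of $K_x$ by Deligne--Lusztig induction:
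\[\chi_x(\gamma)=\varepsilon(\Phi^1)\,R^L_{T_x}\big(\theta_x|_{T_x(k_x)}\big)(\bar\gamma)\ \theta_x(\tau(\gamma)).\]

\begin{rmk}\label{rmk:roche}
If $\theta_x|_{T_x(k_x)}$ is in general position for $L$, then $\chi_x$ is an irreducible character \cite{DL}. If $T_x=T$ and $y$ is general, then $\chi_x$ is induced from Roche's one-dimensional type $(J_x,\theta_x)$, where $J_x\subset K_x$ is the preimage of a Borel subgroup of $L(k_x)$. This type is a cover of $(T(\mcO),\theta_x)$ \cite[\S7]{Roche}. So its multiplicity in a smooth representation $\pi$ is $\dim(\pi_U)^{\theta_x}$.
\end{rmk}

\subsection{Linearization}

The \emph{residue} of $\xi\in\ft_x(F_x)$ is $\Res_x(\xi\omega)\in\ft_x(k_x)$. Fix an element $r_x\in\ft_x(k_x)$ that is regular in $L$.

\begin{lema}\label{lem:linear}
There is $\xi_x\in\ft_x(F_x)$ with residue $r_x$ such that:
\begin{enumerate}
\item $\val\alpha(\xi_x)=-c_\alpha$ for all roots,
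\item the character $\psi^+(Z)=\psi_x(\xi_x,Z)\,\psi_{r_x}(\bar Z)^{-1}$ of $\fk_x$ is $K_x$-invariant, and
\item $\theta_x(\tau(\exp N))=\psi^+(N)$ for all nilpotent $N\in\fk_x$.
\end{enumerate}
\end{lema}
\begin{proof}
Put $D=(h-1)|\Phi|$, so $D+1<p$, and let $E(z)=\sum_{j\le D}z^j/j!$. Consider the lattice
\[\fe=\sum_\alpha \varpi^{\lceil c_\alpha/(D+1)\rceil}\mcO'\,d\alpha^\vee\subset\varpi\ft_x(\mcO').\]
Its image under $d\lambda_i$ is an ideal whose $(D+1)$-st power vanishes modulo $\varpi^{c_i}$. Applying $E$ to each coordinate thus gives a homomorphism $E:\fe\to A'$. It sends $z\,d\alpha^\vee$ to $\alpha^\vee(E(z))$, so it is Galois equivariant. As $\fe$ contains no non-zero constant, we can choose $\xi_x$ with residue $r_x$ and
\begin{equation}\label{eq:xi}
\psi_x(\xi_x,Z)=\theta_x(E(Z))\qquad\text{for all }Z\in\fe\cap\ft_x(\mcO).
\end{equation}

Take for $Z$ the trace of $z\,d\alpha^\vee$. With $z\in\varpi^{c_\alpha}\mcO'$ we get $\val\alpha(\xi_x)\geq-c_\alpha$. If $c_\alpha\geq2$, equality follows by taking $z\in\varpi^{c_\alpha-1}\mcO'$. If $c_\alpha=1$, it follows from $\alpha(r_x)\neq0$. This is (1). Next, $\psi^+(Z)=\psi_x(\xi_x,Z_\ft-\bar Z_\ft)$ only depends on the classes of $d\lambda_i(Z_\ft)$ modulo $\varpi^{c_i}$ for $c_i\geq2$. So (2) follows from Lemma \ref{lem:tau}.

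For (3), let $c_i\geq2$ and let $P(s)$ be the polynomial $\Delta_i(\exp sN)$ modulo $\varpi^{c_i}$. Its degree is at most $(2h-2)\dim\mathfrak u_i\le D$. The identity $P(s+s')=P(s)P(s')$ holds on $\F_p^2$, hence as polynomials. Thus $P'=zP$ with $z=d\lambda_i(N_\ft)$. It follows that $P(s)=E(zs)$ and $z^{D+1}\equiv0$ modulo $\varpi^{c_i}$. Hence $N_\ft-\bar N_\ft$ lies in $\fe$ and its image under $E$ is $\tau(\exp N)$. Now apply \eqref{eq:xi}.
\end{proof}

Let $t\in K_x$ have finite order prime to $p$, and let $Z\in\fk_x$ be fixed by $t$. For $l\in L(k_x)/T_x(k_x)$ write $t^l=l^{-1}\bar t\,l$, and put
\[\Theta_x(t,Z)=\varepsilon(\Phi^1)\sum_{l:\ t^l\in T_x}e(\Phi^1_{t^l})\,\theta_x(t^l)\,\psi_x(\xi_x,l^{-1}\cdot Z).\]

\begin{lema}\label{lem:character}
Let $Y,N\in\fk_x$ commute and be fixed by $t$, with $Y$ as in Lemma \ref{lem:jordan}(2) and $N$ nilpotent. Then $\chi_x(t\exp N)=\Theta_x(t,N)$, and
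\[\Theta_x(t,Y+N)=\varepsilon(\Phi^1)\sum_{l:\ t^l\in T_x,\ l^{-1}\cdot\bar Y\in\ft_x}e(\Phi^1_{t^l}\cap\Phi_{l^{-1}\cdot\bar Y})\,\theta_x(t^l)\,\psi_x\big(\xi_x,l^{-1}\cdot(Y+N)\big).\]
\end{lema}
\begin{proof}
By Lemma \ref{lem:linear}(2), $\psi_x(\xi_x,l^{-1}\cdot Z)=\psi^+(Z)\psi_{r_x}(l^{-1}\cdot\bar Z)$. Let $M=Z_L(\bar t)^\circ$, split the sum defining $\Theta_x$ into $M(k_x)$-orbits, and apply Theorem \ref{thm:springer} to each of them. Its second formula gives the second claim. Its first formula turns $\Theta_x(t,N)$ into $\varepsilon(\Phi^1)\psi^+(N)$ times the character formula \cite[Theorem 4.2]{DL} for $R^L_{T_x}$ at $\bar t\exp\bar N$. We conclude by Lemma \ref{lem:linear}(3), as $\tau(t)=1$.
\end{proof}

\begin{lema}\label{lem:orbits}
The coset $\xi_x+\fk_x^\perp$ is $K_x^\flat$-stable and equals $K_x^+\cdot(\xi_x+\ft_x(\mcO))$. The elements of $\xi_x+\ft_x(\mcO)$ are regular, and no two of them are geometrically conjugate.
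\end{lema}
\begin{proof}
Stability and regularity follow from Lemma \ref{lem:linear}. An element of $W$ relating two points of $\xi_x+\ft_x(\mcO)$ fixes all polar coefficients of $\xi_x$. No reflection does so, hence it is trivial. The map
\[K_x^+/(K_x^+\cap T_x(\mcO))\times(\xi_x+\ft_x(\mcO))\longrightarrow \xi_x+\fk_x^\perp\]
is thus injective. By \eqref{eq:f}, $\max(f(\alpha),1)-c_\alpha=-f(-\alpha)$ for all roots. So its differential identifies $(\fk_x\cap\varpi\g(\mcO))/\varpi\ft_x(\mcO)\oplus\ft_x(\mcO)$ with $\fk_x^\perp$ at each point. Since $K_x^+$ and $\fk_x\cap\varpi\g(\mcO)$ have the same graded pieces, the image has full measure. Being compact, it is everything.
\end{proof}

\section{Orbital integrals}\label{sec:orbital}

Let $H$ be a pinned quasi-split reductive group over $\mcO_v$ whose roots $\Phi_H$ form a subsystem of $\Phi$. Let $a$ be a regular semisimple stable class in $\fh(F_v)$, $\varphi_a$ its point on the Kostant section, and $T_a$ the centralizer of $\varphi_a$. The stable orbit $(H/T_a)(F_v)$ has a map $\inv$ to $H^1(F_v,T_a)$. By Tate--Nakayama duality, a Galois invariant $\kappa\in\Hom(X_*(T_a),\C^\times)$ is a character of this group. Fix a Haar measure on $T_a(F_v)$, give $H(\mcO_v)$ volume one, and put
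\[J^\kappa(H,a)=|D_H(a)|_v^{1/2}\int_{(H/T_a)(F_v)}\kappa(\inv\gamma)\,\mathbf 1_{\fh(\mcO_v)}(\gamma\cdot\varphi_a)\,d\gamma,\]
where $D_H$ is the product of all roots. We will use that the Kostant section commutes with scaling by squares: $c^2\varphi_a$ is $H(F_v)$-conjugate to $\varphi_{c^2a}$, by a value of the cocharacter $2\rho^\vee$.

Let $\Phi_H^\kappa=\{\alpha\in\Phi_H:\kappa(\alpha^\vee)=1\}$. If inertia acts on $X_*(T_a)$ through $W(\Phi_H^\kappa)$, these are the roots of a quasi-split reductive group $H_\kappa$ over $\mcO_v$, the endoscopic group. The class $a$ then defines a class for $H_\kappa$ with the same centralizer.

\begin{thm}[{\cite[Th\'eor\`emes 1.11.1 and 1.12.7]{Ngo}}]\label{thm:ngo}
\leavevmode
\begin{enumerate}
\item If inertia acts through $W(\Phi_H^\kappa)$, then $J^\kappa(H,a)=J^1(H_\kappa,a)$.
\item Let $H_1$ and $H_2$ be related by a Galois equivariant isogeny of root data that is an isomorphism over $\Z_{(p)}$, and let $a_1$ and $a_2$ be corresponding classes. Then $J^1(H_1,a_1)=J^1(H_2,a_2)$, for measures that match under $\operatorname{Lie}T_{a_1}\simeq\operatorname{Lie}T_{a_2}$.
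\end{enumerate}
\end{thm}

The remaining case is the Lie algebra version of \cite[Proposition 7.5]{Kottwitz}, whose argument we recall.

\begin{lema}\label{lem:ramified}
If inertia does not act through $W(\Phi_H^\kappa)$, then $J^\kappa(H,a)=0$.
\end{lema}
\begin{proof}
Embed $H$ in a reductive $\mcO_v$-group $H'$ with connected center and the same derived group, and let $C=H'/H$. The group $H'(\mcO_v)$ preserves $\fh(\mcO_v)$ and maps onto $C(\mcO_v)$. It shifts $\inv$ through the boundary map $\delta:C(F_v)\to H^1(F_v,T_a)$. So if $J^\kappa(H,a)\neq0$, the character $\kappa\circ\delta$ is unramified. Up to inversion, its Langlands parameter is $\sigma\mapsto\sigma(\kappa')/\kappa'$, where $\kappa'$ lifts $\kappa$ to the dual of the centralizer of $\varphi_a$ in $H'$. Hence inertia, which acts through $W(\Phi_H)$, fixes $\kappa'$. The dual group of $H'$ has simply connected derived group, so the stabilizer of $\kappa'$ in $W(\Phi_H)$ is $W(\Phi^\kappa_H)$.
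\end{proof}

\begin{lema}\label{lem:sign}
Let $Y\in\fh(F_v)$ lie in the stable class $a$, and assume that its centralizer extends to a maximal torus of $H$ over $\mcO_v$. Then
\[\kappa(\inv Y)=\prod(-1)^{\val\alpha(Y)},\]
where $\alpha$ runs over representatives of the symmetric Frobenius orbits in $\Phi_H\setminus\Phi_H^\kappa$.
\end{lema}
\begin{proof}
Scaling by a square, we may assume that $a$ is integral. Let $\breve F\supset\breve\mcO$ be the completed maximal unramified extension and $\sigma$ its Frobenius. Write $Y=\gamma\cdot\varphi_a$ with $\gamma\in H(\breve F)$. For each Borel subgroup $B$ containing the centralizer of $Y$, define a cocharacter $\mu_B$ by $\gamma\in U_B(\breve F)\varpi^{\mu_B}H(\breve\mcO)$. If $B$ and $B'$ are adjacent and $\alpha$ is positive only for $B$, then
\[\mu_B-\mu_{B'}=\pm\val\alpha(Y)\,\alpha^\vee,\]
with a sign that does not depend on $B$ and $B'$ \cite{GKM}. Indeed, $\varphi_a$ is regular modulo $\varpi$, and this passes to the Levi quotient of the parabolic subgroup generated by $B$ and $B'$. So $\gamma$ projects to a vertex of its tree at distance exactly $\val\alpha(Y)$ from the apartment.

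The element $\sigma(\gamma)\gamma^{-1}$ centralizes $Y$ and has valuation $\sigma\mu_B-\mu_{\sigma B}$. Up to sign, this cocharacter represents $\inv Y$. As $\kappa$ is $\sigma$-invariant,
\[\kappa(\inv Y)^{\pm1}=\prod_{\alpha>0,\ \sigma^{-1}\alpha<0}\kappa(\alpha^\vee)^{\val\alpha(Y)}.\]
The factor is constant on each Frobenius orbit and is inverted by $\alpha\mapsto-\alpha$. Opposite orbits contribute equally many factors, so they cancel. A symmetric orbit contributes an odd number of factors and has $\kappa(\alpha^\vee)=\pm1$.
\end{proof}

\part{Counting cusp forms}

\section{Strategy}\label{sec:strategy}

Let $\theta=(T_x,\theta_x)_{x\in S}$ be a tuple of polarized local data. It is \emph{untwisted} if each $\theta_x$ kills the $n_G$-torsion of $T_x(k_x)$. The tame parts define a character $\theta_0$ of $\mathbf T(k)$, where $\mathbf T=\prod_{x}\Res_{k_x/k}T_x$. A cocharacter of $\mathbf T_{\bar k}$ has one component for each geometric point of $S$. We call it \emph{special} if all of them are $G(\bar k)$-conjugate to one primitive cocharacter whose centralizer is a maximal proper Levi subgroup. There are finitely many special cocharacters.

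\begin{Def}\label{def:generic}
The tuple $\theta$ is \emph{generic} if $\theta_0\circ\Nm_{k''/k}\circ\lambda$ is non-trivial on $k''^\times$ for each special $\lambda$, where $k''$ is some (any) finite splitting field of $\mathbf T$. An element $r=(r_x)\in\operatorname{Lie}\mathbf T(k)$ is a \emph{generic residue} if each $r_x$ is regular in $L_x$ and $\langle r,d\lambda\rangle\neq0$ for each special $\lambda$.
\end{Def}

Generic residues form the complement of finitely many hyperplanes, so they exist when $q$ is large with respect to $G$ and $\deg S$. We fix one in this part, together with elements $\xi_x$ as in Lemma \ref{lem:linear}. For $v\notin S$ we put $K_v=K_v^\flat=G(\mcO_v)$, $\fk_v=\g(\mcO_v)$ and $\xi_v=0$. Dropping the index denotes the product over all places.

For $b\in G(\A)$, the group $A_b=G(F)\cap bKb^{-1}$ and the Lie algebra $\fa_b=\g(F)\cap b\cdot\fk$ are finite. They are the automorphisms and infinitesimal automorphisms of a $G$-bundle with level structure. We view them inside $K$ and $\fk$, and define
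\begin{equation}\label{eq:d}
I(b)=\sum_{\gamma\in A_b}\prod_{x\in S}\chi_x(\gamma),\qquad d(G,\theta)=\sum_{b\in G(F)\backslash G(\A)/K}\frac{I(b)}{|A_b|}.
\end{equation}
We will see that the last sum is finite and extends \eqref{eq:intro}.

By Lemma \ref{lem:character}, $I(b)$ is a sum over commuting pairs $(t,N)$ with $N$ nilpotent. In Section \ref{sec:higgs} we show that the nilpotency condition can be dropped. The sum then runs over a vector space, and Poisson summation turns it into a count of Higgs fields with an automorphism $t$. These Higgs fields are all elliptic. In Section \ref{sec:stabilization} we stabilize their count, which brings in $\kappa$.

\section{From automorphisms to Higgs fields}\label{sec:higgs}

Let $\Theta=\prod_{x\in S}\Theta_x$. In this section $t$ always denotes an element of finite order prime to $p$.

\begin{lema}\label{lem:cancel}
If $\theta$ is generic, then $I(b)=\sum_{t\in A_b}\sum_{Z\in\fa_b^t}\Theta(t,Z)$.
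\end{lema}
\begin{proof}
Each element of $A_b$ is uniquely $t\exp N$ with $t\in A_b$ and $N\in\fa_b^t$ nilpotent, by Lemma \ref{lem:jordan}(1). So $I(b)$ is the part of the sum with $Z$ nilpotent. As $\fa_b^t$ is finite and stable under $p$-th powers, any $Z$ in it has a Jordan decomposition $Y+N$ in $\fa_b^t$, with $Y=Z^{[p^m]}=Y^{[p^m]}$ for $m$ sufficiently divisible. We fix $Y\neq0$ and show that its terms add up to zero.

The element $Y$ is geometrically conjugate to a point of $\ft(\bar k)$. Hence the connected center of the proper Levi subgroup $Z_G(Y)$ splits over $F\bar k$, and comes from a $k$-torus $C$. By Lemma \ref{lem:jordan}(2), at each place it is $K_v$-conjugate to the constant torus $Z(Z_G(\bar Y))^\circ$, which lies in $L_v$ if $v\in S$. Thus $C(k)\subset A_b$. This group acts by translation on the set of $t\in A_b$ that fix $Y$, and translating $t$ does not change the set of possible $N$.

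Expand $\Theta(t,Y+N)$ by Lemma \ref{lem:character}. A term is indexed by a tuple $(l_x)$ with $l_x^{-1}\cdot\bar Y\in\ft_x$. Reduction and conjugation by $l_x$ embed $C_{k_x}$ in $T_x$, and the roots vanishing on $l_x^{-1}\cdot \bar Y$ kill the image. We get an embedding $j:C\to\mathbf T$. Replacing $t$ by $tz$, with $z\in C(k)$, preserves the index set and multiplies this term by $\theta_0(j(z))$.

The torus $C_{\bar k}$ has a primitive cocharacter $\mu$ whose centralizer is a maximal Levi subgroup. All geometric components of $j$ are conjugate to the inclusion $C_F\subset G_F$, so $j\circ\mu$ is special. By genericity $\theta_0\circ j\neq1$, and the sum over $z$ vanishes.
\end{proof}

Let $\mathcal P(b)$ be the set of pairs $(\varphi,t)\in\g(F)\times G(F)$ with
\[t\cdot\varphi=\varphi,\qquad b^{-1}\cdot\varphi\in\xi+\fk^\perp,\qquad b^{-1}tb\in K^\flat.\]
By Lemma \ref{lem:orbits}, $\varphi$ is regular semisimple, and at $x\in S$ the pair is conjugate to one in $(\xi_x+\ft_x(\mcO_x))\times T_x(k_x)$. We call $t_x$ its second entry. Let $D_t(\varphi)=\prod_{\alpha\in\Phi_t}\alpha(\varphi)\in F^\times$.

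\begin{thm}\label{thm:poisson}
If $\theta$ is generic, then $I(b)=\sum_{l\in K/K^\flat}I^\flat(bl)$, where
\[I^\flat(b)=\sum_{(\varphi,t)\in\mathcal P(b)}q^{(1-g)\dim\g^t}\prod_{x\in S}\varepsilon(\Phi^1_x\setminus\Phi_{t_x})\,\theta_x(t_x)\,|D_t(\varphi)|_x^{-1/2}.\]
\end{thm}
\begin{proof}
Insert the definition of $\Theta$ in Lemma \ref{lem:cancel}, and note that $K/K^\flat=\prod_xL_x(k_x)/T_x(k_x)$. After replacing $b$ by $bl$, the term of $l$ is
\[\sum_{t\in A_b\cap K^\flat}\ \prod_{x\in S}\varepsilon(\Phi^1_x\setminus\Phi_{\bar t})\,q_x^{-|\Phi^1_x\cap\Phi_{\bar t}|/2}\,\theta_x(\bar t)\sum_{Z\in\fa_b^t}\psi(\xi,Z).\]
Apply Poisson summation to $\g^t(F)\subset\g^t(\A)$. The inner sum becomes $\vol(\fk^t)$ times the number of $\varphi\in\g^t(F)$ that define the same character of $\fk^t$ as $\xi$. Both $\varphi$ and $\xi$ define $t$-invariant characters of $\fk$, so this condition says that $(\varphi,t)\in\mathcal P(b)$. The volume is self-dual. As $\fk_v^\perp=\varpi_v^{-2d_v}\fk_v$ for $v\notin S$, \eqref{eq:f} gives
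\[\vol(\fk^t)=[(\fk^\perp)^t:\fk^t]^{-1/2}=q^{(1-g)\dim\g^t}\prod_{x\in S}\ \prod_{\alpha\in\Phi_{t_x}\setminus\Phi^1_x}q_x^{-c_\alpha/2}.\]
Finally, $|D_t(\varphi)|_x=\prod_{\alpha\in\Phi_{t_x}}q_x^{c_\alpha}$ by Lemma \ref{lem:linear}(1).
\end{proof}

\section{Stabilization}\label{sec:stabilization}

Let $\mcB$ be the set of $a\in(\ft/W)(F)$ such that $\varpi_v^{2d_v}a$ is integral for $v\notin S$, and $a$ is in the image of $\xi_x+\ft_x(\mcO_x)$ for $x\in S$. It is finite, since the poles are bounded. For $a\in\mcB$ choose $\tilde a\in\ft(F^{\mathrm{sep}})$ above it. The group $\Gamma=\Gal(F^{\mathrm{sep}}/F)$ moves $\tilde a$ through a homomorphism to $W$. We call $W_a$ its image and $T_a$ the corresponding twist of $T$.

\begin{lema}\label{lem:elliptic}
The image of $\Gal(F^{\mathrm{sep}}/F\bar k)$ in $W_a$ fixes no non-zero cocharacter. Moreover,
\[T_a(F)_{\mathrm{tors}}=\big(X_*(T)\otimes\mu_{n_G}(k)\big)^{W_a},\qquad \widehat T_a^{\,\Gamma}=\big(X^*(T)\otimes\mu_{n_G}(\C)\big)^{W_a},\]
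where $\widehat T_a=\Hom(X_*(T_a),\C^\times)$.
\end{lema}
\begin{proof}
Otherwise the image lies in a maximal parabolic subgroup of $W$. It then fixes a primitive $\lambda$ whose centralizer is a maximal Levi subgroup. So $\langle\tilde a,d\lambda\rangle\omega$ is a rational $1$-form on $X_{\bar k}$, regular outside $S$. The sum of its residues is the pairing of $r$ with a special cocharacter, which is not zero. This contradicts the residue theorem. The two formulas follow from Lemma \ref{lem:torsion}(1) for $G$ and for $G^\vee$.
\end{proof}

For $t\in T_a(F)_{\mathrm{tors}}$ and $\kappa\in\widehat T_a^{\,\Gamma}$ put
\[\Phi_{t,\kappa}=\{\alpha\in\Phi:\alpha(t)=1\text{ and }\kappa(\alpha^\vee)=1\}.\]
For $x\in S$, the unique point of $\xi_x+\ft_x(\mcO_x)$ above $a$ identifies $T_a$ with $T_x$ over $F_x$. So we can view $\Phi_{t,\kappa}$ as a set of roots of $T_x$.

Choose Haar measures on the groups $T_a(F_v)$ whose product is the Tamagawa measure. Let $v\notin S$. If inertia at $v$ acts through $W(\Phi_{t,\kappa})$, the Galois action defines a quasi-split group $H_{t,\kappa}$ over $\mcO_v$ with character lattice $X^*(T)$ and roots $\Phi_{t,\kappa}$. In this case we put
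\[J_v(a,\Phi_{t,\kappa})=J^1(H_{t,\kappa},\varpi_v^{2d_v}\tilde a).\]
Otherwise we put $J_v(a,\Phi_{t,\kappa})=0$.

\begin{thm}\label{thm:formula}
Let $\theta$ be generic and untwisted, and assume that there is a generic residue. Then the sum \eqref{eq:d} is finite and
\[d(G,\theta)=\sum_{a\in\mcB}\frac{q^{(1-g)\rk G}}{\prod_{x\in S}\vol T_x(\mcO_x)}\ \sum_{t\in T_a(F)_{\mathrm{tors}}}\ \sum_{\kappa\in\widehat T_a^{\,\Gamma}}\ \prod_{x\in S}\varepsilon(\Phi^1_x\setminus\Phi_{t,\kappa})\prod_{v\notin S}J_v(a,\Phi_{t,\kappa}).\]
\end{thm}
\begin{proof}
Every $\varphi$ in Theorem \ref{thm:poisson} lies above $\mcB$, so it is elliptic. Only finitely many $G(F)$-classes of them occur, and $I^\flat$ has compact support modulo $G(F)$. Give each $K_v^\flat$ volume one. Then
\[d(G,\theta)=\int_{G(F)\backslash G(\A)}I^\flat(b)\,db.\]
By Lemma \ref{lem:elliptic}, $t^{n_G}=1$ in all terms, so $\theta_x(t_x)=1$. The geometric conjugacy classes of pairs $(\varphi,t)$ are indexed by $a\in\mcB$ and $t\in T_a(F)_{\mathrm{tors}}$. We fix $(a,t)$ and compute its contribution.

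\emph{A base point.} Write $Z_G(t)=H\rtimes\Omega$ as in Lemma \ref{lem:torsion}(2). As $W_a$ fixes $t$, we get a homomorphism $\Gamma\to\Omega$. Suppose that some pair in our class contributes. At each place $v$ its second entry is then conjugate into $G(\mcO_v)$, hence to $t\in T(k)$ over an unramified extension. The first entry is carried into the Lie algebra of the split group $H$, so inertia acts through $W(\Phi_t)$. Therefore, if $\Gamma\to\Omega$ is ramified somewhere, the contribution is zero. The ramified place is outside $S$, so the corresponding terms of the formula vanish too.

Assume now that $\Gamma\to\Omega$ defines an $\Omega$-torsor on $X$. Twisting $H\subset G$ by it gives reductive group schemes $\mcH\subset\mcG$ over $X$, with $\mcH$ pinned and $t$ central in $\mcH$. The induced $G$-bundle is trivial over $F$ and over each $\mcO_v$. So we may identify $\mcG_F$ with $G_F$, and each integral model $\mcG_{\mcO_v}$ is $G(F_v)$-conjugate to the standard one. As base point we take $(\varphi_0,t)$, where $\varphi_0\in\g(F)$ is the point of the Kostant section of $\mcH$ defined by $\tilde a$.

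\emph{Sum over the stable class.} The $G(F)$-classes of our pairs correspond to the elements of $H^1(F,T_a)$ that are trivial in $H^1(F,G)$, or equivalently in all $H^1(F_v,G)$. The sequence
\[0\to\ker^1(F,T_a)\to H^1(F,T_a)\to\bigoplus_vH^1(F_v,T_a)\to\Hom(\widehat T_a^{\,\Gamma},\C^\times)\]
is exact, and the Tamagawa number of $T_a$ is $|\widehat T_a^{\,\Gamma}|/|\ker^1(F,T_a)|$ \cite{Ono,Oesterle}. By Fourier inversion, as in \cite[\S9]{Kottwitz}, the contribution of $(a,t)$ is
\begin{equation}\label{eq:contribution}
q^{(1-g)\dim\g^t}\prod_{x\in S}\varepsilon(\Phi^1_x\setminus\Phi_t)\,|D_t(\varphi_0)|_x^{-1/2}\ \sum_\kappa\prod_vO_v^\kappa.
\end{equation}
Here $O^\kappa_v$ is the integral of $\kappa(\inv\gamma)$ over those $\gamma\in(G/T_a)(F_v)$ with $\gamma\cdot\varphi_0\in\xi_v+\fk_v^\perp$ and $\gamma t\gamma^{-1}\in K^\flat_v$.

\emph{Descent.} To compute $O^\kappa_v$ we conjugate so that $\mcG_{\mcO_v}=G_{\mcO_v}$, and argue as in \cite[Proposition 7.1]{Kottwitz}. The morphism $\mcG/\mcH\to\mcG$, $\gamma\mapsto\gamma t\gamma^{-1}$, is finite. So if $\gamma t\gamma^{-1}$ is integral, the image of $\gamma$ in $\mcG/\mcH$ is integral. By Lang's theorem and smoothness it lifts to $G(\mcO_v)$. Hence the $G(\mcO_v)$-orbits of such $\gamma$ correspond bijectively to the $\mcH(\mcO_v)$-orbits on $(\mcH/T_a)(F_v)$, with the same stabilizers and the same value of $\inv$.

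For $v\notin S$, scale by the square $\varpi_v^{2d_v}$ and apply Theorem \ref{thm:ngo}(1) and Lemma \ref{lem:ramified}. We obtain
\[O_v^\kappa=q_v^{d_v|\Phi_t|}\,|D_t(\varphi_0)|_v^{-1/2}\,J_v(a,\Phi_{t,\kappa}).\]

For $x\in S$, Lemma \ref{lem:orbits} shows that the domain of integration is a single $K^\flat_x$-orbit, with stabilizer $T_x(\mcO_x)$. By descent, its point in $\ft_x(F_x)$ is $G(\mcO_x)$-conjugate to an element of $\operatorname{Lie}\mcH$ to which Lemma \ref{lem:sign} applies. A root in a symmetric orbit vanishes on the polarization $y$, so $c_\alpha$ is even or $1$. Thus
\[O_x^\kappa=\varepsilon\big((\Phi^1_x\cap\Phi_t)\setminus\Phi_{t,\kappa}\big)\big/\vol T_x(\mcO_x).\]

Substitute these values in \eqref{eq:contribution}. The absolute values of $D_t(\varphi_0)$ cancel by the product formula. The powers of $q$ combine to $q^{(1-g)\rk G}$, since $\prod_vq_v^{d_v}=q^{g-1}$. The two signs at $x$ multiply to $\varepsilon(\Phi_x^1\setminus\Phi_{t,\kappa})$.
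\end{proof}

\part{Arithmetic Mirror Symmetry}

\section{Statement}

Recall the $W$-equivariant isogeny $\nu:T^\vee\to T$ of degree prime to $p$. One example is given on cocharacters by $\lambda\mapsto\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle\alpha^\vee$. By equivariance, $\nu$ sends each coroot $\alpha$ of $G^\vee$ to a multiple of $\alpha^\vee$ prime to $p$. A maximal torus $T_x$ of $G_{k_x}$ is a twist of $T$ by an element of $W$. The same element defines $T_x^\vee\subset G^\vee_{k_x}$, and $\nu$ induces an isogeny $T_x^\vee\to T_x$.

We say that $\theta^\vee=(T_x^\vee,\theta_x^\vee)$ is \emph{dual} to $\theta$ if $\theta^\vee_x=\theta_x\circ\nu$ on the pro-$p$ part of $T_x^\vee(\mcO_x)$ for all $x$. Then a root of $G$ and its coroot have the same $c_\alpha$, and polarizations correspond under $\nu$.

\begin{thm}\label{thm:main}
Let $\theta$ and $\theta^\vee$ be dual tuples of polarized local data, both generic and untwisted. Then the sums \eqref{eq:d} are finite and $d(G,\theta)=d(G^\vee,\theta^\vee)$.
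\end{thm}

No generic residue is assumed here. Before the proof, we explain what these numbers count.

\begin{coro}\label{cor:cusp}
Assume also that $\prod_x\chi_x$ is the character of a representation $\rho$ of $K$. Then all $\rho$-isotypic functions on $G(F)\backslash G(\A)$ are cuspidal, and $d(G,\theta)$ is the dimension of the space of $K$-maps from $\rho$ to cusp forms. For split tori it is given by \eqref{eq:intro}.
\end{coro}
\begin{proof}
The quotient $I(b)/|A_b|$ is the dimension of the space of $K$-maps from $\rho$ to functions supported on $G(F)bK$. So the functions in question form a finite-dimensional space of compactly supported functions. It is stable under the Hecke operators outside $S$, and such a space consists of cusp forms \cite[\S8]{VL}. The last claim is Remark \ref{rmk:roche}.
\end{proof}

\begin{ex}
Let $X$ be an elliptic curve with rational $2$-torsion, $S=\{x\}$ a rational point, and $\theta_x$ a tame character of $T$. For $\SL_2$ and $\PGL_2$, the number $d(G,\theta)$ counts the bundles over $k$, with a line at $x$, whose automorphism group contains no torus.

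For $\SL_2$, over $\bar k$ there are $q-3$ Frobenius stable objects on bundles $\mathcal L\oplus\mathcal L^{-1}$, and two on each of the four non-split self-extensions. Each has two forms, so the total is $2q+10$. For $\PGL_2$ in even degree, there are $q$ objects on bundles $\mcO\oplus\mathcal L$, three of them with two forms, and two on the self-extension. In odd degree there are $q+1$ on the stable bundle, three of them with two forms, and one on $\mcO\oplus\mcO(x)$. The total is again $2q+10$.
\end{ex}

\begin{rmk}
Some congruence on $q$ is necessary. For large $q$, the leading coefficient of $d(G,\theta)$ in the setting of \cite{HYu} is $|Z(G)(k)|\,|\pi_1(G)|$. It differs for $\SL_3$ and $\PGL_3$ when $q\equiv2\pmod 3$.
\end{rmk}

\section{Duality between automorphisms and endoscopy}

\begin{lema}\label{lem:large}
Theorem \ref{thm:main} holds if $\theta$ has a generic residue.
\end{lema}
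\begin{proof}
Identify $\ft^\vee$ with $\ft$ by $d\nu$, and take the invariant form on $\g^\vee$ that agrees on it with that of $\g$. Special cocharacters of the two sides correspond up to factors prime to $p$, so $r$ is also a generic residue for $\theta^\vee$. The isogeny $\nu$ identifies the groups $A'$, the lattices $\fe$ and the maps $E$. Hence the same $\xi_x$ satisfies \eqref{eq:xi} on both sides, and the two sets $\mcB$ agree. We compare the two instances of Theorem \ref{thm:formula} for a fixed $a\in\mcB$.

The isogeny $T_a^\vee\to T_a$ is \'etale and both tori have the same Artin $L$-function. Pulling back an invariant volume form, we can therefore factor the two Tamagawa measures into local measures that match on Lie algebras. Isogenous tori over $k_x$ have the same number of points, so $\vol T_x(\mcO_x)=\vol T^\vee_x(\mcO_x)$.

Fix an isomorphism $\mu_{n_G}(k)\simeq\mu_{n_G}(\C)$. By Lemma \ref{lem:elliptic}, the map $(t,\kappa)\mapsto(\kappa,t)$ is a bijection from the pairs for $G$ to the pairs for $G^\vee$. The subsystem attached to $(\kappa,t)$ consists of the coroots of $\Phi_{t,\kappa}$. Hence the signs at the places of $S$ agree. The two subsystems have the same Weyl group, so the conditions on inertia at $v\notin S$ agree as well. When they hold, $\nu$ is an isogeny between the root data of the two groups $H_{t,\kappa}$ and $H_{\kappa,t}$. Their factors $J_v$ are then equal by Theorem \ref{thm:ngo}(2).
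\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ run over the positive integers congruent to $1$ modulo $|W|\prod_{x\in S}\deg x$, and let $k_n/k$ have degree $n$. Over $k_n$, the places of $S$ stay inert and the tori $T_x$ keep their type. Composing $\theta$ and $\theta^\vee$ with norms gives dual, generic and untwisted tuples, with the same $c_\alpha$ and the same polarizations. For large $n$ they have a generic residue, so Lemma \ref{lem:large} applies. We descend to $n=1$.

Call a function of $n$ \emph{exponential} if it is a finite sum $\sum_ic_i\beta_i^n$ with $\beta_i\in\C^\times$. If such a function vanishes for large $n$, it vanishes for all $n$. Let $\Sigma$ be a large multiple of the divisor $S$. The image of $K$ modulo $\Sigma$ is the group of points of a connected algebraic subgroup $\mathbf K\subset\Res_{\Sigma/k}G$. The functions $\prod_x\chi_x$ on the groups $\mathbf K(k_n)$ are, up to a fixed sign, the trace functions of one $\ell$-adic complex on $\mathbf K$. For the factors $\theta_x\circ\tau$ this is Lang's construction, and for the Deligne--Lusztig characters it is \cite{Lusztig,Shoji}. By the Grothendieck trace formula, their sum over the $k_n$-points of any variety over $\mathbf K$ is exponential.

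For large $n$, Theorem \ref{thm:poisson} and Lemma \ref{lem:elliptic} show that $I(b)=0$ unless the $G$-bundle of $b$ has an elliptic Higgs field with poles bounded by $\Sigma$. If a bundle is sufficiently unstable, in terms of $G$, $g$ and $\deg\Sigma$ only, all its Higgs fields with such poles preserve a proper parabolic reduction. So there is an open substack of finite type $\mcU\subset\operatorname{Bun}_G$ that contains the support of $I$ for all large $n$. For a fixed $b\in G(\A)$, the function $n\mapsto I(b)$ is a sum over the points of an automorphism group, hence exponential. It follows that $I$ is supported on $\mcU$ also for $n=1$. This proves finiteness.

Enlarge $\Sigma$ so that the bundles in $\mcU$ with a trivialization on $\Sigma$ form a scheme $V$ of finite type. As $\mathbf K$ is connected, the part of \eqref{eq:d} over $\mcU(k_n)$ is
\[\frac1{|\mathbf K(k_n)|}\sum_{\substack{(b,\gamma)\in V(k_n)\times\mathbf K(k_n)\\ b\gamma=b}}\ \prod_{x\in S}\chi_x(\gamma).\]
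This is a quotient of exponential functions, and it equals $d(G,\theta)$ for $n=1$ and for large $n$. The same holds for $G^\vee$. The two quotients agree for large $n$. Clearing denominators, they agree for $n=1$.
\end{proof}

\section{Local systems}

Fix $\ell\neq p$ and an isomorphism $\Ql\simeq\C$. As in the introduction, let $\theta_{x,1},\dots,\theta_{x,n}$ be distinct characters of $\mcO_x^\times$, of order prime to $n$ and with trivial product. They define a tuple $\theta$ for the split torus of $\PGL_n$.

\begin{thm}\label{thm:local-systems}
If $\theta$ is generic, then $|\Loc(\SL_n)|=|\Loc(\PGL_n)|$.
\end{thm}
\begin{proof}
Let $\nu$ be induced by $\SL_n\to\PGL_n$ and put $\theta^\vee=\theta\circ\nu$. As the orders are prime to $n$, both tuples are generic and untwisted. By Theorem \ref{thm:main}, it suffices to prove that
\[d(\PGL_n,\theta)=|\Loc(\SL_n)|\qquad\text{and}\qquad d(\SL_n,\theta^\vee)=|\Loc(\PGL_n)|.\]
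Let $J\subset\GL_n(\A)$ be the product of Roche's groups for $x\in S$ and of the $\GL_n(\mcO_v)$ for $v\notin S$. Since the $\theta_{x,i}$ are distinct, an irreducible representation of $\GL_n(F_x)$ contains the type $(J_x,\theta_x)$ exactly when its parameter restricts to $\iota_x$ on inertia. It is then a full principal series and contains the type once. Local systems with monodromies $\iota_x$ are irreducible: otherwise the determinant of a subsystem would be a Hecke character that is non-trivial on $k^\times$. The first equality now follows from multiplicity one and the Langlands correspondence \cite{LL}.

For the second one, fix $x_0\in S$. For each character $\eta$ of $k^\times$ with $\eta^n=1$, choose an extension to a tame character of $\mcO_{x_0}^\times$, and let $\theta^\eta$ be the twist of $\theta$ by it. Let $\Pi_\eta$ be the set of cuspidal representations of $\GL_n(\A)$ that contain $(J,\theta^\eta)$, modulo unramified twists. We show that both sides equal $\sum_\eta|\Pi_\eta|$.

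\emph{The Galois side.} As $H^2(\Gamma,\Q/\Z)=0$, an element of $\Loc(\PGL_n)$ lifts to a representation of $\Gamma$ with determinant of finite order. On inertia at $v$, the lift is $\iota_v$ times a character $\eta_v$, where $\iota_v=1$ for $v\notin S$. No non-trivial twist preserves $\iota_x$, because its order would both divide $n$ and be prime to $n$. Hence $\eta_v$ is unique, so it is Frobenius invariant and is a character of $\mcO_v^\times$. The character $\eta=\prod_v\eta_v|_{k^\times}$ does not depend on the lift, and the determinant shows that $\eta^n=1$. Twisting by Hecke characters, we can replace $(\eta_v)$ by any family with the same $\eta$. So there is a lift with monodromy $\theta^\eta$, unique up to unramified twists, and it is irreducible as before. By \cite{LL}, $|\Loc(\PGL_n)|=\sum_\eta|\Pi_\eta|$.

\emph{The automorphic side.} Let $V$ be the space of $(J\cap\SL_n(\A),\theta^\vee)$-equivariant functions on $\SL_n(F)\backslash\SL_n(\A)$, which has dimension $d(\SL_n,\theta^\vee)$. For $c\in k^\times$ put $\delta=\operatorname{diag}(c,1,\dots,1)$. The operators $f\mapsto\theta(\delta)^{-1}f(\delta^{-1}\,\cdot\,\delta)$ define an action of $k^\times/k^{\times n}$ on $V$. Its eigenspace $V_\eta$ consists of the functions that extend to $\GL_n(F)$-invariant, $(J,\theta^\eta)$-equivariant functions on $\GL_n(F)\SL_n(\A)J$.

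Decompose $V_\eta$ under the scalar matrices in this set, and extend each possible eigencharacter to one Hecke character $\zeta$. These $\zeta$ represent the possible central characters modulo $n$-th powers of unramified characters. Extend functions first by $\zeta$ and then by zero. This identifies the eigenspace with the $(J,\theta^\eta)$-equivariant cusp forms on $\GL_n(\A)$, with central character $\zeta$, that are fixed under multiplication by $\beta\circ\det$ for all unramified Hecke characters $\beta$ with $\beta^n=1$.

Each cuspidal $\pi$ containing $(J,\theta^\eta)$ contributes one line $\C f_\pi$, and the characters $\beta$ permute these lines. To get $\dim V_\eta=|\Pi_\eta|$, it remains to check that $\beta$ fixes $f_\pi$ when $\pi\otimes\beta\simeq\pi$. In that case $\beta_x=1$ for $x\in S$, since the $\theta_{x,i}$ are distinct. The Whittaker function of $f_\pi$, for the additive character defined by $\omega$, is non-zero at a point $b$ with $\val\det b_v=-n(n-1)d_v$ for all $v\notin S$. So $\beta$ acts on $f_\pi$ by $\beta(\det b)=1$.
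\end{proof}

\end{document}
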